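# Canonizing $K_h$-minor-free graphs in time $2^{O(h^2\log^2 h)}\,n^{O(1)}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lokshtanov, Pilipczuk, Pilipczuk and Saurabh showed that $K_h$-minor-free graphs can be canonized in time $f(h)\,n^{O(1)}$, for a function $f$ not known to be computable. We give a different algorithm, with $f(h)=2^{O(h^2\log^2h)}$. For graphs of Euler genus $g$ it runs in time $2^{O(g\log g)}n^{O(1)}$.

## 1. Introduction

A *labeling* of a set $U$ is a bijection $U\to[|U|]$. A *canonical labeling* of a graph is a labeling such that the resulting labeled graph depends only on the isomorphism type. Computing one solves Graph Isomorphism.

**Previous results.** Ponomarenko [P] gave a polynomial-time isomorphism test for $K_h$-minor-free graphs for each fixed $h$. Building on Babai's quasipolynomial algorithm, Grohe, Neuen and Wiebking [GNW] obtained time $n^{\operatorname{polylog}h}$. For general graphs, Hajiaghayi and JafariRaviz [HJ] recently announced time $n^{O(\log n)}$.

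To our knowledge, the only fixed-parameter algorithm for the parameter $h$ is that of Lokshtanov, Pilipczuk, Pilipczuk and Saurabh [LPPS]. It comes with no computable bound on the dependence on $h$. Explicit bounds were known in special cases. Neuen [N] tests isomorphism of $K_{3,t}$-minor-free graphs in time $2^{O(t^4\log t)}n^{O(1)}$, and of graphs of Euler genus $g$ in time $2^{O(g^4\log g)}n^{O(1)}$. For treewidth $k$, Grohe, Neuen, Schweitzer and Wiebking [GNSW] obtain time $2^{k\operatorname{polylog}k}n^{O(1)}$.

**New result.** Call a graph *$d$-sparse* if each of its minors has average degree at most $d$. All graphs are simple, and $d\ge4$ is an integer.

**Theorem 1.** *There is a deterministic algorithm that, given $d$ and a vertex-colored $d$-sparse graph with $n$ vertices, computes a canonical labeling in time $2^{O(d^2\log d)}n^{O(1)}$.*

All implied constants are absolute. Known density bounds give the following consequences.

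| Class | $d$ | Previous parameter factor | New factor |
|---|---|---|---|
| no $K_h$ minor | $O(h\sqrt{\log h})$ [Ko, T] | no computable bound [LPPS] | $2^{O(h^2\log^2h)}$ |
| no $K_{3,t}$ minor | $O(t)$ [KP] | $2^{O(t^4\log t)}$ [N] | $2^{O(t^2\log t)}$ |
| Euler genus $g$ | $O(\sqrt g)$, by Euler's formula | $2^{O(g^4\log g)}$ [N] | $2^{O(g\log g)}$ |

Our bound is incomparable with $n^{\operatorname{polylog}h}$, and it does not improve the bound for treewidth. The proof uses no result of [LPPS].

**Outline.** A *sweep family* on a set $V$ is a family of subsets of $V$ that contains all prefixes of some linear order of $V$, including $\emptyset$ and $V$. A construction is *invariant* if every isomorphism between two inputs carries one output to the other. A linear order can rarely be chosen invariantly, but a small sweep family often can.

**Proposition 2.** *Let $G$ be a connected colored $d$-sparse graph on $n$ vertices whose color classes are independent sets. In time $d^{O(d^2)}n^{O(1)}$ one can invariantly compute a nonempty set $X\subseteq V(G)$ and a sweep family on $X$.*

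Sections 3 and 4 derive Theorem 1 by deleting $X$ and recursing. The resulting tree decomposition may have unbounded adhesion, which sweep families make harmless. Sections 5 and 6 reduce Proposition 2 to $O(d)$ levels of highly regular graphs. Sections 7 and 8 treat those graphs.

## 2. Tools

We use the standard polynomial-time algorithms for permutation groups: membership, orbits, blocks, pointwise stabilizers and kernels [Se].

Color refinement invariantly computes an ordered *equitable* partition of a colored graph. This means that the edges between any two classes form a biregular graph. Two classes are *adjacent* if this graph has an edge.

Let $\Gamma_e$ be the class of finite groups whose composition factors all embed in $\mathrm{Sym}(e)$. It is closed under subgroups, quotients and extensions. We use three further results.

**(T1)** [AST] A vertex-weighted $K_t$-minor-free graph on $n$ vertices has a set of at most $t^{3/2}\sqrt n$ vertices whose deletion leaves components of at most half the total weight.

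**(T2)** [BCP; for the linear exponent see LS] A primitive $\Gamma_e$-group of degree $b$ has order at most $b^{Ce}$, for an absolute constant $C$.

**(T3)** (The polynomial grid theorem [CC] combined with the flat wall theorem [KTW].) Let $H$ be $K_t$-minor-free, with treewidth at least a suitable polynomial in $t$ and $r$. Then there are a set $A$ of at most $12288t^{24}$ vertices, an induced subgraph $\Omega$ of $H-A$, an $r$-wall $W\subseteq\Omega$, and a set $\partial$ of at least $r$ vertices of the outer cycle of $W$, such that:

- only vertices of $\partial$ have neighbors in $H-A-V(\Omega)$ among the vertices of $\Omega$;
- $\Omega$ can be turned into a planar graph $\Omega'$ by repeating the following step: take a separation $(V_1,V_2)$ of order at most 3 with $\partial\subseteq V_1$, delete $V_2\setminus V_1$, and make $V_1\cap V_2$ a clique.

A $d$-sparse graph has no $K_{d+2}$ minor. Results (T1) and (T3) are used only in the analysis.

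**Lemma 3.** *Let $Y$ be an independent set in a $d$-sparse graph, all of whose vertices have degree at most $a$, where $a\geq2$. Make the neighborhood of each $y\in Y$ a clique and delete $Y$. Every subgraph of the resulting graph has average degree at most $ad/2$.*

*Proof.* Consider a subgraph with vertex set $V'$. Contract each $y$ that has a neighbor in $V'$ into a uniformly random such neighbor. This gives a minor on $V'$ that contains each edge of the subgraph with probability at least $2/a$. ∎

## 3. Canonization with a sweep family

We use labeling cosets, as in [GNSW, SW]. A *labeling coset* of $U$ is a set $\Lambda=\Theta\lambda$, where $\lambda$ is a labeling and $\Theta\le\mathrm{Sym}(|U|)$. It is stored as $\lambda$ and generators of $\Theta$.

An *object* over $U$ is built by forming tuples and multisets from constants, elements of $U$, and labeling cosets of subsets of $U$. Its image $O^\lambda$ is obtained by replacing each element $u$ by $\lambda(u)$ and each coset $\Psi$ by $\Psi\lambda^{-1}$.

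Images have unique encodings computable in polynomial time, so we can compare them. Indeed, a coset on an ordered set is encoded by its lexicographically least element and its group. The group is encoded by listing, for all $i,j$, its least element that fixes $1,\dots,i-1$ and maps $i$ to $j$, if there is one.

A coset $\Lambda$ *settles* $O$ if $O^\lambda$ is the same for all $\lambda\in\Lambda$. *To settle $O$* means to invariantly replace a given coset by a subcoset that settles $O$. There are three basic operations.

- To settle an element $u$, keep the labelings that give $u$ the least possible label.
- To settle a tuple, settle its entries in order.
- Given an invariant nonempty collection of subcosets that each settle $O$, *minimize*: keep those with the least image of $O$, and take the smallest coset containing them. This coset settles $O$, because all labelings with a given image of $O$ form a coset.

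The next lemma adapts Luks's dynamic programming over subsets [L].

**Lemma 4.** *Let $\mathcal A$ be a sweep family on $V\subseteq U$, given as part of the input. Suppose each $v\in V$ has an object $O_v$, and we have a procedure that settles these objects. Then $\{(v,O_v):v\in V\}$ can be settled with at most $|\mathcal A||V|$ calls to that procedure and polynomial overhead.*

*Proof.* Let $\Lambda_\emptyset$ be the given coset. Process the nonempty sets $A\in\mathcal A$ by increasing size. For each $v\in A$ such that $\Lambda_{A\setminus\{v\}}$ is defined, start from that coset and settle $v$, then $O_v$. Each result settles $\{(u,O_u):u\in A\}$. If there is at least one result, minimize to obtain $\Lambda_A$. Since $\mathcal A$ contains a full chain, $\Lambda_V$ is defined. ∎

**Lemma 5.** *Given a sweep family $\mathcal A$ on $V$, the following objects over $V$ can be settled in time polynomial in $|\mathcal A|$ and $|V|$: (a) a relation of arity at most 4; (b) a labeling coset $\Psi$ of a subset $N\subseteq V$.*

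*Proof.* (a) Use induction on the arity, taking for $O_v$ the relation obtained by fixing the first coordinate to be $v$. Relations of arity 0 are constants.

(b) Add a disjoint copy $\tilde N$ of $N$. The given coset $\Lambda$ and $\Psi$ define a labeling coset $\Lambda\times\Psi$ of $V\cup\tilde N$, in which $\tilde N$ receives the last labels. Apply Lemma 4, where $O_v$ is the copy of $v$ for $v\in N$ and a constant otherwise. All pairs $(\lambda,\psi)$ in the result have the same map $\psi\lambda^{-1}$. If $\Theta$ is the group of $\Psi$, they therefore have the same $\Psi\lambda^{-1}=\Theta\psi\lambda^{-1}$. Restrict the result to $V$. ∎

## 4. Proposition 2 implies Theorem 1

Subdivide every edge and give the new vertices a new color. The color classes are now independent. The graph is still $d$-sparse, since each of its minors becomes a minor of the old graph after deleting vertices of degree at most 2. A canonical labeling of the new graph orders the old vertices canonically. Components can be treated separately and then sorted, so we assume that the graph $G$ is connected.

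**The decomposition.** Define a tree whose nodes are connected vertex sets. The root is $V(G)$. At a node $Z$, apply Proposition 2 to $G[Z]$ to obtain a set $X_Z$ with a sweep family. The children of $Z$ are the components of $G[Z]-X_Z$. The sets $X_Z$ partition $V(G)$, so there are at most $|V(G)|$ nodes.

Put $U_Z=N(Z)\cup X_Z$. This set is contained in the union of the sets $X_{Z'}$ along the path from the root to $Z$. For each node $Z'$ on this path and each member $A$ of its family, take the union of $A$ with the sets $X_{Z''}$ of all proper ancestors $Z''$ of $Z'$, and intersect it with $U_Z$. This gives an invariant sweep family on $U_Z$ of size $d^{O(d^2)}n^{O(1)}$.

**The dynamic program.** Working upwards, we compute a labeled colored graph $F_Z$ and a labeling coset $\Psi_Z$ of $N(Z)$. Both are invariant in $(G,Z)$, and they satisfy:

> $(*)$ Every $\psi\in\Psi_Z$ extends to an isomorphism $G[Z\cup N(Z)]\to F_Z$.

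Let $Z_1,\dots,Z_q$ be the children of $Z$. Let $O$ be the object over $U_Z$ that consists of the colored graph $G[U_Z]$ and the multiset of pairs $(F_{Z_j},\Psi_{Z_j})$, where each $F_{Z_j}$ is a constant. Starting from the coset of all labelings of $U_Z$ that give $N(Z)$ the first labels, we settle $O$. To do so, we distribute $O$ among the vertices of $U_Z$. Call a child *small* if it has at most $d$ neighbors, and *large* otherwise.

*Small children.* Form a graph from $G[U_Z]$ by making the neighborhood of every small child a clique. In rounds, simultaneously delete all vertices of current degree at most $d^2/2$. By Lemma 3, every vertex is eventually deleted. Let $T_w$ be the closed neighborhood of $w$ at the start of the round in which it is deleted. Every clique is contained in some $T_w$. Assign to $w$ the colored graph $G[T_w]$ and the pairs of all small children whose neighborhoods lie in $T_w$.

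To settle this data, try every ordering of $T_w$, settle its elements in that order, and minimize. There are $d^{O(d^2)}$ orderings.

*Large children.* Again proceed in rounds. Every $w\in U_Z$ that is adjacent to between 1 and $d$ remaining large children is assigned the pairs of all of them. Then all assigned children are removed. Each round makes progress: the remaining large children and their neighbors form a bipartite minor, which has a vertex of degree at most $d$, and that vertex is not a child. Each $w$ receives pairs in at most one round.

To settle the at most $d$ pairs assigned to $w$, try every ordering of them, apply Lemma 5(b) to each in turn, and minimize.

Let $O_w$ be all the data assigned to $w$, and apply Lemma 4. Children with equal pairs have equal neighborhoods, so they are assigned to the same vertices. Hence the objects $O_w$ determine $O$, including multiplicities. The resulting coset $\Lambda_Z$ therefore settles $O$.

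Extend any $\lambda\in\Lambda_Z$ to $Z\cup N(Z)$ as follows.

1. For each $j$, choose $\psi_j\in\Psi_{Z_j}$ such that $\psi_j\lambda^{-1}$ is lexicographically least.
2. Sort the children by $(F_{Z_j},\psi_j\lambda^{-1})$, breaking ties arbitrarily.
3. In this order, extend each $\psi_j$ by $(*)$, and give the vertices of $Z_j$ the next unused labels, in the order given by that extension.

The resulting labeled graph is obtained by gluing the graphs $F_{Z_j}$ to $G[U_Z]^\lambda$ along the maps $\psi_j\lambda^{-1}$. It depends only on $O^\lambda$, and so not on $\lambda$. Call it $F_Z$, and let $\Psi_Z$ be the restriction of $\Lambda_Z$ to $N(Z)$. Both are invariant, and $(*)$ holds.

At the root, $F_Z$ is a canonical form of $G$. One top-down pass of the extension procedure produces a corresponding labeling. The total time is $d^{O(d^2)}n^{O(1)}$. ∎

## 5. Disjoint lifts of trees

Fix a graph with an equitable partition. Let $\mathcal T$ be a rooted tree whose nodes are distinct classes, such that adjacent nodes are adjacent classes. A *lift* of $\mathcal T$ chooses one vertex from each node so that adjacent nodes get adjacent vertices. The root, the leaves and the branching nodes cut $\mathcal T$ into paths, called *segments*.

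The following is a variant of a lemma of [GNW].

**Lemma 6.** *If $\mathcal T$ has $s$ segments and each of its classes has at least $m$ vertices, then $\mathcal T$ has at least $m/(s+1)$ disjoint lifts.*

*Proof.* Take a maximum number $k$ of disjoint lifts. Let $I_C$ be the set of vertices they use in a class $C$. For a subtree with top node $C$, call $x\in C\setminus I_C$ *good* if the subtree has $k+1$ disjoint lifts that use exactly $I_C\cup\{x\}$ in $C$, and *bad* otherwise. Let $\varepsilon(C)$ be the fraction of $C$ that is bad for the whole subtree below $C$. At a leaf, $\varepsilon(C)=0$.

Consider a segment with lower end $C'$ and upper end $C$. Direct the edges between its consecutive classes upwards. Let $S$ consist of the vertices of $C'$ that are not bad for the subtree below $C'$. Let $W\subseteq C$ consist of the vertices that are bad for the *branch* formed by the segment and that subtree.

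Our lifts give $k$ disjoint directed paths from $S$ to $I_C\cup W$. If $k+1$ such paths existed, augmentation would give $k+1$ disjoint paths from $I_{C'}\cup\{x'\}$ to $I_C\cup\{x\}$, with $x'$ good and $x\in W$. Then $x$ would be good for the branch, a contradiction. By Menger's theorem, some $k$ vertices meet all directed paths from $S$ to $W$.

Start at a uniformly random vertex of $C'$ and walk upwards, choosing neighbors uniformly. By biregularity, the position is uniform in every class. So the walk meets those $k$ vertices with probability at most $k/m$. Hence
$$|W|/|C|\le\varepsilon(C')+k/m.$$
A vertex that is good for all branches at $C$ is good for their union. By induction, $\varepsilon\le sk/m$ at the root. No vertex of the root class is good, so $1\le k/m+sk/m$. ∎

## 6. Reduction to homogeneous graphs

### 6.1 Definitions

An *incidence graph of rank $a$*, where $2\le a\le d$, is a connected $d$-sparse bipartite graph $H$ with nonempty sides $P$ and $Y$, in which the vertices of $Y$ have degree $a$ and distinct neighborhoods.

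Let $H^\circ$ be the graph on $P$ that joins two vertices if they have a common neighbor. Write $\operatorname{dist}$ for *half* the distance in $H$. On $P$ this is the distance in $H^\circ$. All distances below refer to $\operatorname{dist}$. For $v\in P$, let $B(v,r)=\{x\in P:\operatorname{dist}(v,x)\le r\}$.

For $\bar s=(s_1,s_2,s_3)\in V(H)^3$, individualize the $s_i$ and run color refinement on $H$. A vertex is *$\bar s$-loose* if its class has at least 16 vertices. An *$(L,\rho)$-claw at $v$* consists of

- a triple $\bar s$ with pairwise distances greater than $L$, and
- a connected set $T$ of $\bar s$-loose vertices that contains a neighbor of each $s_i$,

such that $T$ and $\bar s$ lie within distance $\rho$ of $v$.

The *profile* of $v\in P$ records the following, for all integer parameters from $0$ to $|V(H)|$. Larger parameters give no new information.

1. The size $|B(v,r)|$.
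2. The *$r$-load* of $v$. This is the sum, over all ordered pairs $x,y\in P$ at distance at most $r$, of the fraction of $x$–$y$ geodesics in $H^\circ$ that contain $v$.
3. The number of components of $H^\circ[B(v,\rho)\setminus B(v,\ell)]$ that contain a vertex at distance $\rho$ from $v$.
4. Whether there is an $(L,\rho)$-claw at $v$.

Profiles are invariant and computable in polynomial time. Call $H$ *homogeneous* if all vertices of $P$ have the same profile.

**Proposition 7.** *Given a homogeneous incidence graph of rank $a$, one can invariantly compute a sweep family on $P$ in time $|P|^{O(1)}d^{O(ad)}$.*

### 6.2 Proposition 7 implies Proposition 2

Run color refinement on $G$. Let $X=C_0$ be the first class of minimum size, and put $m=|X|$. Order the other classes $C_1,\dots,C_t$ by always taking the first unused class that is adjacent to a used one. The *parent* of $C_i$ is the first earlier class adjacent to it.

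Let $G_i=G[C_0\cup\dots\cup C_i]$, and let $n_i$ be its number of components. Thus $n_0=m$ and $n_t=1$. By equitability, every component of $G_i$ meets each of $C_0,\dots,C_i$. We enforce three conditions for all $i\geq1$.

**(A)** All vertices of $C_i$ are adjacent to the same number $a_i$ of components of $G_{i-1}$.

**(B)** All components of $G_i$ contain equally many vertices of $X$.

Under (A), contracting the components of $G_{i-1}$ in $G_i$ gives a minor with $a_i|C_i|$ edges and at most $|C_i|+m\le2|C_i|$ vertices. Hence $a_i\le d$. Call $i$ *merging* if $a_i\ge2$.

Let $i$ be merging and let $K$ be a component of $G_i$. Contract the components of $G_{i-1}$ inside $K$ to form a side $P$. Keep one vertex of $C_i\cap K$ for each distinct neighborhood in $P$. This gives an incidence graph $H_K$ of rank $a_i$. It is invariant if we identify each kept vertex with its neighborhood.

**(C)** Every $H_K$ is homogeneous.

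If a condition fails, it provides an invariant nonconstant function on $C_i$ or on $X$. In case (C), give each $x\in X$ the profile of the component of $G_{i-1}$ that contains it. Refine the coloring by the first such function and start again. This happens fewer than $n$ times, so we may assume (A)–(C).

**Lemma 8.** *The sum of $a_i$ over all merging indices $i$ is $O(d)$.*

*Proof.* Suppose there are $r\ge1$ merging indices. The parent paths from their classes to $C_0$ form a tree with at most $2r-1$ segments. By Lemma 6 it has $k\ge m/(2r)$ disjoint lifts. Each lift meets each $G_i$ in a nonempty connected set. Let $j$ be least with $n_j\le k$.

We partition $V(G)$ into connected parts. In every component of $G_j$ that meets a lift, grow the traces of the lifts into a partition into connected sets. Every other component of $G_j$ is a part by itself. This gives at most $2k$ parts. For $i=j+1,\dots,t$, add each $y\in C_i$ to the part of its lift if it lies in one, and otherwise to the part of an arbitrary earlier neighbor. For every $i\ge j$, each part meets $G_i$ in a connected set.

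Let $i>j$, and consider a part $Q$ that contains a lift. The lift has a vertex in $C_i$. So $Q$ is adjacent to at least $a_i-1$ parts that share its component of $G_i$ but not its component of $G_{i-1}$. Different indices $i$ give different parts. Contracting all parts gives a minor in which at least half the vertices have degree at least $\sum_{i>j}(a_i-1)$. Therefore
$$\sum_{i>j}(a_i-1)\le2d.$$

Next, $n_i\le n_{i-1}/a_i$ for all $i$, and $n_{j-1}>m/(2r)$ if $j>0$. Hence $\prod_{1\le i<j}a_i<2r$. It follows that $r\le 2d+1+\log_2(2r)$, so $r=O(d)$. It also follows that $\sum_{1\le i<j}(a_i-1)<2r$. Together with $a_j\le d$, these bounds prove the lemma. ∎

We now construct a sweep family $\mathcal A_K$ on $K\cap X$ for every component $K$ of every $G_i$. For $i=0$ this is trivial. At a non-merging index nothing changes.

At a merging index, Proposition 7 gives a sweep family $\mathcal B$ on the $b_i=n_{i-1}/n_i$ components of $G_{i-1}$ inside $K$. Let $\mathcal A_K$ consist of all sets
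$$A\cup\bigcup_{K''\in B}(K''\cap X),$$
where $B\in\mathcal B$, $K'$ is one of the $b_i$ components, and $A\in\mathcal A_{K'}$. This is an invariant sweep family.

At this step the size bound grows by a factor $b_i^{O(1)}d^{O(a_id)}$. Since $\prod_ib_i=m$, Lemma 8 shows that the final family on $X$ has size $m^{O(1)}d^{O(d^2)}$. The running time is polynomial in this bound and in $n$. ∎

## 7. The geometry of homogeneous graphs

Fix a homogeneous incidence graph $H$. In this section $n=|P|$.

The *closure* $S(\bar s)$ of a triple $\bar s\in P^3$ is the least set $S\subseteq V(H)$ that contains $\bar s$ and, for every $\bar t\in S^3$, contains all vertices that are not $\bar t$-loose. Closures under small color classes are also used in [GNW, N].

Call two vertices of $P$ equivalent if they have the same distance to each vertex of $S(\bar s)$. Let $w(\bar s)$ be the largest size of an equivalence class.

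**Proposition 9.** *Some $\bar s\in P^3$ has $w(\bar s)\le d^{O(1)}$.*

Let $\beta(r)=|B(v,r)|$, which does not depend on $v$. Let $D$ be the largest size of a *sphere* $\{x\in P:\operatorname{dist}(v,x)=r\}$ with $v\in P$. Always $w(\bar s)\le D\le n$. So in proving Proposition 9 we may assume that $D$ exceeds any fixed polynomial in $d$. This case distinction is modeled on the ring-like and toroidal cases for vertex-transitive graphs [B, DM], but we do not assume that $H$ has any automorphisms.

The $r$-loads are all equal, and their sum is at most $n(r+1)\beta(r)$. So
$$\text{every vertex has $r$-load at most }(r+1)\beta(r).\tag{1}$$
We use (1) in the manner of Coulhon and Saloff-Coste [CS].

### 7.1 Growth and small boundaries

**Lemma 10.** $\beta(r)\le d^{O(1)}(r+1)^2$.

*Proof.* The graph $H^\circ$ is regular, so by Lemma 3 its degree is at most $ad/2$. Given $P'\subseteq P$, choose a vertex of $Y$ witnessing each edge of $H^\circ[P']$. Apply (T1) to the subgraph induced by $P'$ and these vertices, with unit weights on $P'$. Replace the separator vertices in $Y$ by their neighbors in $P'$. This gives at most $c\sqrt{|P'|}$ vertices, with $c=d^{O(1)}$, that split $H^\circ[P']$ into components of size at most $|P'|/2$.

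Starting from $P$, apply this repeatedly to components with more than $s$ vertices. Each application charges $c/\sqrt{|P'|}$ to each vertex of $P'$. Since sizes at least halve, at most $4cn/\sqrt s$ vertices are deleted in total.

Take $s=(8c(r+1))^2$. By (1), the deleted vertices meet all geodesics of at most half of the $n\beta(r)$ ordered pairs at distance at most $r$. Every other pair lies in one remaining component. Thus $n\beta(r)/2\le ns$. ∎

The next argument follows an idea of Benjamini, Finucane and Tessera [BFT].

**Lemma 11.** *Put $\rho_i=(27^i-1)/2$. If some sphere contains three vertices at pairwise distance at least $27^j$, then $\beta(\rho_j)\ge28^j$.*

*Proof.* Let $\gamma_1,\gamma_2,\gamma_3$ be geodesics in $H^\circ$ from the center $v$ to the three vertices, parametrized by the distance from $v$. Fix $i<j$, and put $\rho=\rho_i$ and $q=2\rho+1=27^i$. Let $\tau$ be the last time at which two of the geodesics, say $\gamma_1$ and $\gamma_2$, are at distance less than $q$. Their ends are at least $27q$ apart, so the geodesics continue for at least $13q$ steps after $\tau$.

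- If $\tau\ge3q$, take the points $\gamma_1(\tau+lq)$ for $-3\le l\le12$ and $\gamma_2(\tau+lq)$ for $1\le l\le12$. They lie within distance $12q+2\rho$ of $\gamma_1(\tau)$.
- If $\tau<3q$, take the points at times $lq$, for $3\le l\le12$, on all three geodesics. They lie within distance $12q$ of $v$.

In both cases we have at least 28 points at pairwise distance at least $q$. Their $\rho$-balls are disjoint and lie in one ball of radius $12q+3\rho\le\rho_{i+1}$. So $\beta(\rho_{i+1})\ge28\beta(\rho_i)$. ∎

**Lemma 12.** *There is a nondecreasing function $g$ with $k\le g(k)\le(2k)^{O(1)}$ and the following property. If $D>g(k)$, then every $A\subseteq P$ with $|A|\le n/2$ and $|N_{H^\circ}(A)|\le k$ has $|A|\le g(k)$.*

*Proof.* Let $j$ be least with $(28/27)^j>8k$, and put $g(k)=48k\cdot27^j$. Suppose $|A|>g(k)$. Let $R$ be least with $\beta(R)\ge2|A|$.

Each vertex of $A$ has at least $\beta(R)/2$ vertices outside $A$ within distance $R$, and all geodesics to them meet $N_{H^\circ}(A)$. By (1), $|A|\le2k(R+1)$. Hence $R\ge2\cdot27^j+1$ and $\beta(R-1)<4k(R+1)$.

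Let $q=2\rho+1\le R$. Along a geodesic of length $R$ starting at $v$, we can place at least $(R-\rho)/q\ge(R+1)/(2q)$ disjoint $\rho$-balls inside $B(v,R-1)$. So $\beta(\rho)\le8k(2\rho+1)$.

In particular $\beta(\rho_j)<28^j$. By Lemma 11, every sphere is covered by two balls of radius $27^j$. Thus $D\le16k(2\cdot27^j+1)\le g(k)$, a contradiction. ∎

Replacing the vertices of a separator that lie in $Y$ by their neighbors gives a version for $H$:

> **(2)** If $|\Sigma|\le\sigma$ and $D>g(d\sigma)$, then every union of components of $H-\Sigma$ contains either at most $g(d\sigma)$ or more than $n/2$ vertices of $P$.

### 7.2 Short detours

**Lemma 13.** *Let $\ell\ge1$, and suppose $D$ exceeds a suitable polynomial in $d$ and $\ell$. Then there is an integer $\rho=\rho(\ell)$ with $\ell<\rho\le(d\ell)^{O(1)}$ such that, for every $u\in P$, the sphere of radius $\rho$ around $u$ lies in one component of $H^\circ[B(u,\rho)\setminus B(u,\ell)]$.*

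*Proof.* We work in $H^\circ$. Put $M=g(2\beta(\ell))+3$ and $\varepsilon=1/(4M\beta(2\ell))$. By Lemma 10 there is an integer $r$ with $2\beta(\ell)+\ell<r\le(d\ell)^{O(1)}$ and
$$\beta(r)\le(1+\varepsilon)\beta(r-\ell-1).$$
We may assume that $\beta(r)\le n/2$ and $D>g(2\beta(\ell))$. Fix $o\in P$. Let $F=B(o,r)$, and let $F'$ be the sphere of radius $r$ around $o$. Then $|F'|\le\varepsilon\beta(r-\ell-1)$.

The set $B(o,r-\ell-1)\setminus B(o,\ell)$ has at least $\beta(r-\ell-1)/2$ vertices. Choose a maximal subset $U$ of it with pairwise distances greater than $2\ell$. Then
$$|U|\ge\frac{\beta(r-\ell-1)}{2\beta(2\ell)}\ge2M|F'|.$$
The balls $B_u=B(u,\ell)$ for $u\in U$ are disjoint, lie in $F$, and avoid $o$.

Put $\rho=2r+1$ and suppose the conclusion fails. By homogeneity it fails at every vertex. For $u\in U$, choose a component of $B(u,\rho)\setminus B_u$ that reaches distance $\rho$ and avoids $o$. It contains a path that starts next to $B_u$, inside $F$, and ends outside $F$. So $F\setminus B_u$ has a component $E_u$ that is adjacent to $B_u$, meets $F'$ and avoids $o$.

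Suppose $x\in E_u\cap E_{u'}$ with $u\ne u'$. Follow a path in $F$ from $o$ to $x$ until it first meets $B_u\cup B_{u'}$, say in $B_u$. Then $B_u$ lies in the component of $F\setminus B_{u'}$ containing $o$, so it avoids $E_{u'}$. The connected set $E_{u'}\cup B_{u'}$ therefore lies in $E_u$.

Consequently the nonempty sets $E_u\cap F'$ form a laminar family, which has at most $2|F'|$ distinct members. Some $M$ vertices $u_1,\dots,u_M$ give the same member. We can order them so that $E_{u_{i+1}}\cup B_{u_{i+1}}\subseteq E_{u_i}$.

The set $A=E_{u_1}\setminus(E_{u_M}\cup B_{u_M})$ avoids $F'$, so all its neighbors lie in $B_{u_1}\cup B_{u_M}$. It contains $u_2,\dots,u_{M-1}$, so $g(2\beta(\ell))<|A|\le n/2$. This contradicts Lemma 12. ∎

Thus a path whose ends are at distance at least $\rho(\ell)$ from $u$ can be rerouted inside $B(u,\rho(\ell))$ to avoid $B(u,\ell)$. We need this for two balls. Put $R=\rho(3\rho(\ell))$. If $D$ exceeds a suitable polynomial in $d$ and $\ell$, then:

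> **(3)** If $x,x'\in P$ are at distance at least $R$ from both $u,u'\in P$, then some $x$–$x'$ path in $H^\circ$ avoids $B(u,\ell)\cup B(u',\ell)$ and stays within distance $\operatorname{dist}(x,x')+2R$ of $x$.

To see this, start with a geodesic. If $\operatorname{dist}(u,u')>2\rho(\ell)$, make two detours, which lie in disjoint balls. Otherwise make one detour around $B(u,3\rho(\ell))$.

### 7.3 There are no claws

Put $\alpha=12288(d+2)^{24}$, $\kappa=g(d(\alpha+3))$ and $L=\kappa+1$.

**Lemma 14.** *If $D$ exceeds a suitable polynomial in $d$ and $\rho$, then there is no $(L,\rho)$-claw at any vertex of $P$.*

*Proof.* Let $r$ be a sufficiently large polynomial in $d$ and $\rho$.

*A flat region.* Suppose $H$ has treewidth less than $\sigma$. Then deleting some set of at most $\sigma$ vertices leaves components with at most $n/2$ vertices of $P$ each. If $n\ge2\sigma$, some union of them has between $n/4$ and $n/2$ vertices of $P$. By (2), this is impossible when $D>4g(d\sigma)$. So we may apply (T3), and we obtain $A,\Omega,W,\partial,\Omega'$ with $|A|\le\alpha$.

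Call the components of $\Omega-V(\Omega')$ *cells*. Each cell has at most three neighbors in $\Omega$, and they form a clique in $\Omega'$. This follows by induction on the reduction steps, because a clique lies on one side of any separation.

> **(4)** Every minor model of $K_5$ or $K_{3,3}$ in $\Omega$ has a branch set contained in a cell.

Otherwise, a branch set that meets a cell also meets its neighborhood. The traces of the branch sets on $\Omega'$ then form a model in a planar graph, which is impossible.

*Cells are small.* Let $C$ be a cell. It has at most $\alpha+3$ neighbors in $H$. At least $r-3$ vertices of $\partial$ are neither in $C$ nor adjacent to $C$. Each of these is in $P\setminus C$ or has a neighbor on the outer cycle that is. Hence $|P\setminus C|\ge(r-3)/3>\kappa+\alpha+3$.

By (2), the other components of $H-N(C)$ together contain more than $n/2$ vertices of $P$. By (2) again, $|C\cap P|\le\kappa$. In particular, any two vertices of a cell are at distance at most $\kappa$.

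*A ball inside $\Omega$.* For $1\le j\le r/10$, let $O_j$ be the cycle of $W$ formed by the horizontal and vertical paths numbered $3j$ and $r-3j$. These cycles are disjoint and nested. A central subwall inside all of them contains more than $\alpha\beta(3\rho+1)$ vertices of $P$. So it contains some $v\in P$ at distance greater than $3\rho$ from $A$.

Consider the two components of $W-O_j$ that contain $v$ and the outer cycle. Split $O_j$ into three arcs, each adjacent to both components and each with more than $\kappa$ vertices of $P$. A path in $\Omega-O_j$ between the two components would complete a $K_5$ model that contradicts (4).

So every path in $\Omega$ from $v$ to $\partial$ meets every $O_j$, and has more than $6\rho$ edges. It follows that all vertices of $H$ within distance $3\rho$ of $v$ lie in $\Omega$.

*No claw at $v$.* Suppose $(\bar s,T)$ is an $(L,\rho)$-claw at $v$. Consider the equitable partition obtained by individualizing $\bar s$. For each $i$, choose a class that meets $T$ and contains a neighbor of $s_i$. Every vertex of this class is then adjacent to $s_i$. Connect the three chosen classes by a minimal tree of classes that meet $T$. This tree has at most three segments, and its classes have at least 16 vertices. Lemma 6 gives four disjoint lifts, each adjacent to all of $s_1,s_2,s_3$.

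Vertices in one class have the same distance from $s_1$. So the lifts lie within distance $2\rho$ of $s_1$, and hence in $\Omega$. No lift lies in a cell, since $\operatorname{dist}(s_1,s_2)>\kappa+1$. No $s_i$ lies in a cell, since all four disjoint lifts would then meet the at most three neighbors of that cell. So three of the lifts and the three $s_i$ form a $K_{3,3}$ model that contradicts (4).

There is thus no $(L,\rho)$-claw at $v$. By homogeneity there is none at any vertex of $P$. ∎

### 7.4 Proof of Proposition 9

Let $\ell=L+1$, and let $R=d^{O(1)}$ be as in (3). We may assume that $D$ is so large that (3) holds, that there is no $(L,35R)$-claw, and that $n>\beta(14R)$. In particular, every vertex of $P$ starts a geodesic of length $14R$ in $H^\circ$.

Let $\bar s$ consist of the points at positions $0$, $7R$ and $14R$ on one such geodesic, and let $S=S(\bar s)$. A *spread triple* is a set of three vertices of $S$ at pairwise distance at least $3R$.

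**Claim.** *If a spread triple lies within distance $31R$ of $x\in P$, then $\operatorname{dist}(x,S)<2R$.*

Suppose not. Take the subgraph of $H$ induced by the vertices outside $S$ that are within distance $34R$ of $x$. Let $T$ be its component containing $x$, and let $\Sigma=N_H(T)\cap S$, which is nonempty.

By the definition of closure, all vertices of $T$ are loose for every triple from $S$. Since there is no claw, $\Sigma$ has no three vertices at pairwise distance greater than $L$. So each vertex of $\Sigma$ is within distance $L$ of one of two members of $\Sigma$. Choose $u,u'\in P$ within distance $1/2$ of these two members. Every vertex of $P$ that is in $\Sigma$ or adjacent to $\Sigma$ then lies in $B(u,\ell)\cup B(u',\ell)$.

Some member $z$ of the spread triple is at distance at least $3R/2$ from both $u$ and $u'$. Choose $x'\in P$ within distance $1/2$ of $z$. Both $x$ and $x'$ are at distance at least $R$ from $u$ and $u'$. So (3) yields a walk in $H$ from $x$ to $z$ that avoids $\Sigma$ and stays within distance $34R$ of $x$. But the first vertex of $S$ on this walk belongs to $\Sigma$. This contradiction proves the claim.

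Call $v\in P$ *covered* if a spread triple lies within distance $16R$ of $v$. The vertex $s_1$ is covered.

Let $v$ be covered and let $v'$ be a neighbor of $v$ in $H^\circ$. The claim applies to the points at positions $0$, $7R$ and $14R$ on a geodesic starting at $v'$. It gives a vertex of $S$ within distance $2R$ of each. These three vertices form a spread triple that covers $v'$.

So every vertex of $P$ is covered. By the claim, every vertex of $P$ is within distance $2R$ of $S$. Equivalent vertices are therefore within distance $4R$ of each other, and $w(\bar s)\le\beta(4R)\le d^{O(1)}$. ∎

## 8. Proof of Proposition 7

**Lemma 15.** *Let $\Theta\le\mathrm{Sym}(q)$ be a $\Gamma_e$-group. In each case below, one can compute in polynomial time a linear order of $[q]$, depending only on the data given, with the stated property.*

*(a) If all orbits have size at most $w$, then every prefix has at most $w^{Ce}$ images under $\Theta$.*

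*(b) Suppose $\Theta$ induces a $\Gamma_{15}$-group on a given invariant set $S$, and the pointwise stabilizer of $S$ has orbits of size at most $w$. Then every prefix has at most $q^{15C+1}w^{Ce}$ images.*

*Proof.* Start from the canonical generators of Section 3, so that all choices depend only on the group.

(a) Order the orbits consecutively. This reduces the problem to a transitive group of degree $w\geq2$. Choose a system of $b\ge2$ blocks on which it acts primitively. By (T2), the kernel of this action has index at most $b^{Ce}$. Its orbits have size at most $w/b$. Use the order obtained inductively for the kernel.

(b) The pointwise stabilizer of $S$ is normal, and $\Theta$ acts on its orbits as a $\Gamma_{15}$-group. Order these orbits by (a). Order the elements of each orbit by (a), applied to the group induced on it by its setwise stabilizer. A prefix is described by a prefix of the orbits, the next orbit, and a prefix of that orbit. There are at most $q^{15C}\cdot q\cdot w^{Ce}$ images of such a description. ∎

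Let $H$ be homogeneous of rank $a$, and put $e=\max(15,\lfloor ad/2\rfloor)$. The graph $H^\circ$ has degree at most $e$, and the vertices of $Y$ have distinct neighborhoods. So $|V(H)|\le(1+2^e)|P|$.

Compute $w=\min_{\bar s}w(\bar s)$. By Proposition 9, $w\le d^{O(1)}$. For each minimizing triple $\bar s$ we construct a sweep family on $P$ that is invariant in $(H,\bar s)$. The output is the union of these at most $|P|^3$ families. Fix such a triple and put $S=S(\bar s)$.

**Layers.** Define $V_0\subsetneq V_1\subsetneq\dots\subsetneq V_l=S\cup P$, starting with $V_0=\{s_1,s_2,s_3\}$. At step $i$, each triple $\bar t\in V_{i-1}^3$ has an ordered list of sets $E_i(\bar t,1),E_i(\bar t,2),\dots$, and $V_i$ is the union of $V_{i-1}$ with all these sets.

- Until $S$ is reached, the list consists of the classes of size at most 15 obtained by individualizing $\bar t$ and running color refinement.
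- After that, the list is the single set $N_{H^\circ}(t_1)$ if $t_1\in P$, and is empty otherwise.

Let $\mathfrak S_i$ be the relational structure on $V_i$ that records $\bar s$, the sets $V_j$ for $j\le i$, all distances in $H$, and the relations $\{(\bar t,u):u\in E_j(\bar t,k)\}$ for $j\le i$ and all $k$.

An automorphism of $\mathfrak S_i$ that fixes $V_{j-1}$ pointwise preserves each set $E_j(\bar t,k)$. So the kernel of the restriction from $V_j$ to $V_{j-1}$ has orbits of size at most 15 in the first phase, and at most $e$ in the second. Hence $\mathrm{Aut}(\mathfrak S_i)$ is a $\Gamma_e$-group that induces a $\Gamma_{15}$-group on $S\cap V_i$. Since distances are recorded, the pointwise stabilizer of $S\cap V_i$ has orbits of size at most $w$. All subgroups inherit these properties.

We construct sweep families $\mathcal A_i$ on $V_i$, all of size at most
$$\Phi=2|V(H)|^{15C+2}w^{Ce}=|P|^{O(1)}d^{O(ad)}.$$
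Let $\mathcal A_0$ consist of all subsets of $V_0$. Given $\mathcal A_{i-1}$, we first extend it to $V_i$ and then compress it.

**Extension.** Write $V=V_{i-1}$. Take a linear order of $V$ whose prefixes lie in $\mathcal A_{i-1}$. The triples that lexicographically precede $\bar t$ form a set
$$I=(A_1\times V\times V)\cup(\{t_1\}\times A_2\times V)\cup(\{t_1\}\times\{t_2\}\times A_3)$$
with $A_1,A_2,A_3\in\mathcal A_{i-1}$. For *every* choice of $A_1,A_2,A_3\in\mathcal A_{i-1}$, of $\bar t$ and $k$, and of $E\subseteq E_i(\bar t,k)$, form the set
$$V\cup\bigcup_{\bar u\in I}\bigcup_{k'}E_i(\bar u,k')\cup\bigcup_{k'<k}E_i(\bar t,k')\cup E.$$
Together with $\mathcal A_{i-1}$, these sets form an invariant sweep family on $V_i$ of size at most $\Phi^3\,2^e\,|V(H)|^{O(1)}$.

**Compression.** Use this family and Lemma 5(a) to settle $\mathfrak S_i$, starting from all labelings of $V_i$. The group $\Theta$ of the resulting coset $\Lambda$ consists of automorphisms of the labeled copy of $\mathfrak S_i$. So Lemma 15(b) applies to it and gives an order of the labels. Put
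$$\mathcal A_i=\{\lambda^{-1}(J):\lambda\in\Lambda,\ J\text{ a prefix of this order}\}.$$
This is an invariant sweep family of size at most $\Phi$. It is computed by listing the orbits of the prefixes under $\Theta$.

Finally, intersect the members of $\mathcal A_l$ with $P$. There are at most $|V(H)|$ steps, each taking time polynomial in $\Phi$ and $2^e$. This proves Proposition 7, and with it Proposition 2 and Theorem 1. ∎
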